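\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assum}[thm]{Assumption}
\newtheorem{defn}[thm]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}

\title{The Lyapunov spectrum of a large random neural network}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the network $h(t+1)=J\phi(h(t))+\sigma\xi(t+1)$ in $\R^N$, where $\phi$ is a sigmoid such as $\tanh$, $\xi$ is white noise, and $J$ is a fixed random matrix with independent entries of variance $g^2/N$. Its Lyapunov exponents are defined by letting $t\to\infty$ at fixed $N$. We prove that, for all $g,\sigma>0$, their empirical distribution converges almost surely to an explicit law as $N\to\infty$. In particular, the number and the sum of the positive exponents are of order $N$ exactly when mean-field theory predicts chaos. We also prove that the stationary law of the network has the Gaussian profile predicted by mean-field theory, at every coupling strength and every positive noise level. The entries of $J$ may have any centered sub-Gaussian law with a bounded density.
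\end{abstract}

\section{Introduction}

\noindent{\bf Lyapunov spectra in high dimension.} Ruelle \cite{Ru} asked whether the Lyapunov exponents of a large dynamical system have a limiting distribution as the size of the system grows. When they do, the number of unstable directions is proportional to the size, and the chaos is called extensive. The exponents are defined by an infinite-time limit at fixed size, and this order of limits is the main difficulty. For products of independent random matrices, the limit was found by Newman \cite{Ne} and by Isopi and Newman \cite{IN}. With the limits in the opposite order, the question belongs to free probability and was answered in \cite{Ka,Tu,HM}. The Jacobians along an orbit of a nonlinear system are neither independent nor free. Even with noise, proving that a single exponent is positive is a substantial task \cite{BXY,BBP}.

A standard model of high-dimensional chaos is the random neural network of Sompolinsky, Crisanti and Sommers \cite{SCS}. We study its noisy discrete-time version, due to Molgedey, Schuchhardt and Schuster \cite{MSS}:
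\begin{equation}\label{model}
h(t+1)=J\phi(h(t))+\sigma\xi(t+1),\qquad h(t)\in\R^N .
\end{equation}
The matrix $J$ is sampled once and then kept fixed. Mean-field theory predicts that the coordinates of $h(t)$ become Gaussian, and that the network is chaotic when $g^2$ times the mean of $\phi'(h_i)^2$ exceeds one. Mean-field limits for this and related models were proved in \cite{BG,MoS,DLZ}, on bounded time intervals and from initial states independent of $J$. They give no information on the stationary law at fixed $N$, which might be carried by rare traps adapted to $J$. Engelken, Wolf and Abbott \cite{EWA} computed the full spectrum of such networks numerically. They observed that its shape stabilizes as $N$ grows, and proposed random matrix approximations for it. To our knowledge, the existence of the limit has not been proved for any such nonlinear network.

In this paper we prove that the limit exists for (\ref{model}) for all $g,\sigma>0$, and we identify it. The formula is the one obtained by pretending that the Jacobians are free, and we do not claim it as a new prediction. What is new is that it holds for the actual dynamics, with time sent to infinity first.

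\vspace{5pt}
\noindent{\bf Basic ideas.} The Jacobian of (\ref{model}) is the product of $J$ with a diagonal matrix. Xi, Yang and Yin \cite{XYY} studied the eigenvalues of such a product when the second factor is deterministic. They pass from eigenvalues to singular values, compute these for Gaussian entries by rotation invariance, reach general entries by comparison, and use a separate lower bound to return to the eigenvalues. Like them, we work with singular values and reach general entries by comparison. For Lyapunov exponents, infinitely many diagonal factors appear, and all of them depend on $J$. The proof has three steps: (A) the empirical law of the diagonal factors in the stationary state (Theorem \ref{thm:stat}); (B) the singular values of a product of finitely many Jacobians (Proposition \ref{prop:finite}); (C) the passage from finite products to exponents (Proposition \ref{prop:glue}).

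Step (A) is the longest. By comparison with Gaussian couplings, we show that any initial state can create only a bounded amount of non-Gaussian behavior during its whole future. In a limiting Hilbert space, this makes the mean-field dynamics continuous for the weak topology, so that recurrent states are the only possible traps. We then show that a recurrent state can create no non-Gaussian behavior at all. Averaging the path density over $J$ is the method of \cite{BG,MoS}, and its extension to non-Gaussian entries follows the idea of \cite{DLZ}. The mean-field map is the analogue of the recursion in \cite{MeS}. Our treatment of recurrent states is modeled on the Kac--Rice count of equilibria \cite{WT}.

In Step (B), concentration at speed nearly $N^2$ allows a union bound over all diagonal factors. In Step (C), we use the noise at two consecutive times to join two long products while losing only $O(N)$ in the logarithmic volume. Exterior powers and small-ball bounds for affine forms are used in a similar spirit for determinants in \cite{Han,HS}.

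\vspace{5pt}
\noindent{\bf Conventions.} For $x\in\R^N$ we write $\langle x\rangle=N^{-1}\sum_i x_i$ and $\|x\|_N^2=\langle x^2\rangle$. Functions and products of vectors are taken coordinatewise. For a matrix, $\|A\|$ is the operator norm and $\wedge^kA$ is the $k$-th exterior power. We abbreviate ``bounded and Lipschitz'' to BL. The letter $Z$ denotes a standard Gaussian variable, and
\[
f_v(a):=\E f(a+\sqrt v Z),\qquad\text{so that }(f_v)_w=f_{v+w}.
\]
``Almost surely'' refers to the matrices $J=J_N$, which may be coupled arbitrarily. We write $\E_J$ for the expectation over $J$, and $\E$ for expectations with $J$ fixed. The constants $C,c,K$ never depend on $N$.

\section{The main results}

We first define the model and state the main theorem. We then state the results of Steps (A)--(C) and deduce the theorem from them.

\subsection{Definition of the model}

Fix $g,\sigma>0$. In (\ref{model}), the $\xi(t)$ are independent standard Gaussian vectors, independent of $J$.

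\begin{assum}\label{ass}
(i) $J_{ij}=g\chi_{ij}/\sqrt N$, where the $\chi_{ij}$ are independent copies of a real sub-Gaussian variable with mean zero, variance one and a bounded density.

(ii) The function $\phi$ is odd, concave on $[0,\infty)$, and $|\phi|\le1$. Its derivative is Lipschitz and satisfies $e^{-C(1+a^2)}\le\phi'(a)\le1$.

(iii) For some $\kappa>0$, we have $\sup_{b\in\R}\E|\phi'(\sigma Z)-b|^{-\kappa}<\infty$.
\end{assum}

The function $\phi=\tanh$ satisfies (ii). It satisfies (iii) with $\kappa=1/4$, since $\phi'(\sigma Z)$ then has a density at most $C(1-s)^{-1/2}$ on $(0,1)$.

For fixed $J$, the vector $J\phi(h)$ stays in a compact set. By Doeblin's condition, the chain has a unique stationary law $\pi_N$. The derivative of $h(t)$ with respect to $h(0)$ is
\[
M(t)=JD(t-1)\cdots JD(0),\qquad D(s):=\mathrm{diag}\,\phi'(h(s)).
\]
Let $A_k(t):=\E\log\|\wedge^kM(t)\|$, with $h(0)\sim\pi_N$. By Kingman's theorem, the Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_N$ satisfy, for almost every realization of the noise,
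\begin{equation}\label{kingman}
\sum_{j\le k}\lambda_j=\lim_{t\to\infty}\frac1t\log\|\wedge^kM(t)\|=\lim_{t\to\infty}\frac{A_k(t)}t=\inf_{t}\frac{A_k(t)}t .
\end{equation}
They depend only on $J$. Every initial state gives the same values, because $h(1)$ has a density, $\pi_N$ has a positive density, and $JD(0)$ is invertible.

\subsection{The main theorem}

The function $F(q):=\sigma^2+g^2\E\phi(\sqrt qZ)^2$ is bounded and increasing, and $F(q)/q$ is strictly decreasing. Hence $F$ has a unique fixed point $q_*$, which attracts all its orbits. Set
\[
d:=\phi'(\sqrt{q_*}Z).
\]
For $\alpha\in[0,1)$, let $\lambda(\alpha)$ be the unique solution of
\begin{equation}\label{lambda}
\E\,\frac{g^2d^2}{e^{2\lambda(\alpha)}+\alpha g^2d^2}=1 .
\end{equation}
This function is continuous and strictly decreasing. It starts at $\lambda(0)=\frac12\log(g^2\E d^2)$ and tends to $-\infty$ as $\alpha\to1$.

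\begin{thm}[Limit of the Lyapunov spectrum]\label{thm:main}
Under Assumption \ref{ass}, almost surely, for every $\alpha\in(0,1)$,
\begin{equation}\label{main}
\frac1N\sum_{j\le\alpha N}\lambda_j\to\int_0^\alpha\lambda(u)\,du,\qquad
\lambda_{\lceil\alpha N\rceil}\to\lambda(\alpha).
\end{equation}
In particular, $N^{-1}\sum_j\delta_{\lambda_j}$ converges weakly to the image under $\lambda$ of the uniform law on $(0,1)$.
\end{thm}

\begin{cor}[Extensive chaos]\label{cor}
Let $\alpha_0$ be the zero of $\lambda$ if $g^2\E d^2>1$, and let $\alpha_0=0$ otherwise. Almost surely,
\[
\frac1N\#\{j:\lambda_j>0\}\to\alpha_0,\qquad
\frac1N\sum_{j}\max(\lambda_j,0)\to\frac12\Big(\E\log(1+\alpha_0g^2d^2)-\alpha_0\Big).
\]
Both limits are positive if and only if $g^2\E d^2>1$. If $\phi=\tanh$ and $g>1$, they stay bounded away from zero as $\sigma\downarrow0$.
\end{cor}

\noindent{\it Remark 1:} Let $T$ be a deterministic diagonal matrix whose entries have the limiting law of $d$. By \cite{HL}, the Brown measure of the free limit of $TJ$ gives mass $\alpha$ to $\{|z|>e^{\lambda(\alpha)}\}$. This measure is the deformed circular law of the type studied in \cite{XYY}. Thus the limit in Theorem \ref{thm:main} is the law of $\log|z|$ under the deformed circular law. Setting $d\equiv1$ in (\ref{lambda}) gives Newman's triangle law.

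\vspace{5pt}
\noindent{\it Remark 2:} The value $\lambda(0)$ is the prediction of \cite{MSS} for the top exponent. The theorem gives $\liminf_N\lambda_1\ge\lambda(0)$, so the network is chaotic wherever chaos was predicted. We do not prove the matching upper bound, since our argument does not exclude $o(N)$ outlying exponents. We also do not treat $\sigma=0$ or continuous time.

\vspace{5pt}
\noindent{\it Remark 3:} Apart from making $J$ invertible, the density in Assumption \ref{ass}(i) is used only in Lemma \ref{lem:minors}. Theorem \ref{thm:stat} below therefore also holds for sign couplings.

\subsection{The stationary law and products of Jacobians}

\begin{thm}[Stationary law]\label{thm:stat}
Almost surely, for every BL function $f$,
\[
\int\big|\langle f(h)\rangle-\E f(\sqrt{q_*}Z)\big|\,\pi_N(dh)\to0 .
\]
\end{thm}

Let $\nu$ be the free multiplicative convolution of the law of $d^2$ with the Marchenko--Pastur law, scaled to have mean $g^2$.

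\begin{prop}[Finite products]\label{prop:finite}
Almost surely, the following holds for every $t$. Let $D_0,\dots,D_{t-1}$ be any sequences of diagonal matrices with entries in $[0,1]$, possibly depending on $J$. Suppose that the empirical law of the entries of each $D_s$ tends to the law of $d$. Then the empirical law of the squared singular values of $JD_{t-1}\cdots JD_0$ tends to $\nu^{\boxtimes t}$.
\end{prop}

\begin{prop}[Long products]\label{prop:glue}
There is a constant $C$ such that, almost surely, for all large $N$ and all $k\le N$ and $t\ge1$,
\begin{equation}\label{sandwich}
\frac{A_k(t)-CN}{t+2}\le\sum_{j\le k}\lambda_j\le\frac{A_k(t)}t .
\end{equation}
\end{prop}

\subsection{Proof of Theorem \ref{thm:main}}

Fix a realization of the matrices for which the three results above hold. By Lemmas \ref{lem:norm} and \ref{lem:minors}, we may also assume $\|J\|\le K$ and $|\det J|\ge e^{-CN}$ for large $N$.

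We first compute the $S$-transform of $\nu$. Given $\alpha\in(0,1)$, choose $\tau>0$ with $\E[\tau d^2/(1+\tau d^2)]=\alpha$. At the point $-\alpha$, the $S$-transform of $d^2$ equals $(1-\alpha)\tau/\alpha$, and that of the Marchenko--Pastur law equals $1/(g^2(1-\alpha))$. Hence $1/S_\nu(-\alpha)=g^2\alpha/\tau$, and this equals $e^{2\lambda(\alpha)}$ by (\ref{lambda}).

Let $Q_t:(0,1)\to[0,\infty)$ be the decreasing quantile function of $\nu^{\boxtimes t}$. Lemma \ref{lem:HM} gives $Q_t(u)^{1/t}\to e^{2\lambda(u)}$ for every $u$. Since $Q_t$ is monotone and at most $(4g^2)^t$, it follows that
\begin{equation}\label{free}
\frac1{2t}\int_0^\alpha\log Q_t(u)\,du\to\int_0^\alpha\lambda(u)\,du\qquad(t\to\infty).
\end{equation}

Now fix $\alpha$, let $k=\lfloor\alpha N\rfloor$, and fix $t$ so large that $Q_t((1+\alpha)/2)>0$. Start the chain from $\pi_N$. By Theorem \ref{thm:stat}, the empirical law of each $D(s)$ tends to the law of $d$ in probability. Proposition \ref{prop:finite} holds for all sequences of diagonal matrices, so it applies to these. The norm $\|\wedge^kM(t)\|$ is the product of the $k$ largest singular values, and therefore
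\[
Y_N:=\frac1N\log\|\wedge^kM(t)\|\to\frac12\int_0^\alpha\log Q_t(u)\,du\qquad\text{in probability.}
\]
We also have
\[
t\log K\ge Y_N\ge\frac k{N^2}\log|\det M(t)|\ge-C\sum_{s<t}\big(1+\|h(s)\|_N^2\big).
\]
The right side is bounded in $L^2$, so $A_k(t)/N=\E Y_N$ has the same limit. Divide (\ref{sandwich}) by $N$, let $N\to\infty$, and then let $t\to\infty$ using (\ref{free}). This proves the first limit in (\ref{main}). The second follows by taking difference quotients in $\alpha$, since the $\lambda_j$ are ordered and $\lambda$ is continuous. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
By (\ref{main}) and the bound $\lambda_1\le\log K$, the two limits are $\alpha_0$ and $\int_0^{\alpha_0}\lambda$. Differentiating in $\alpha$ and using (\ref{lambda}) verifies that
\[
\int_0^\alpha\lambda(u)\,du=\frac12\,\E\log\big(1+\alpha e^{-2\lambda(\alpha)}g^2d^2\big)+\alpha\lambda(\alpha)-\frac\alpha2 ,
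\]
which gives the stated formula. Let $\phi=\tanh$ and $g>1$. As $\sigma\downarrow0$, $q_*$ decreases to the unique positive solution $q_0$ of $q=g^2\E\phi(\sqrt qZ)^2$. The Gaussian Poincar\'e inequality is strict for the nonlinear function $\phi$, so $q_0<g^2q_0\E\phi'(\sqrt{q_0}Z)^2$. The last claim follows by continuity.
\end{proof}

\subsection{Outline of the paper}

Section \ref{sec:tools} lists the known results that we use. Sections \ref{sec:entropy} and \ref{sec:stat} carry out Step (A). Steps (B) and (C) are in Sections \ref{sec:finite} and \ref{sec:glue}.

\section{Basic tools}\label{sec:tools}

\begin{lem}[{\cite[Theorem 4.4.5]{Ve}}]\label{lem:norm}
There is $K\ge1$ with $\PP(\|J\|>Ks)\le2e^{-s^2N}$ for all $s\ge1$.
\end{lem}

\begin{lem}[Talagrand \cite{Ta}]\label{lem:tal}
A convex $L$-Lipschitz function of independent variables with values in $[-b,b]$ deviates from its median by more than $s$ with probability at most $4\exp(-s^2/(16b^2L^2))$.
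\end{lem}

\begin{lem}[{\cite[Theorem 1.1]{RV}}]\label{lem:RV}
Suppose that a random vector has independent real coordinates with densities bounded by $B$. Then its orthogonal projection onto any $j$-dimensional subspace has a density bounded by $(CB)^j$, where $C$ is an absolute constant.
\end{lem}

\begin{lem}[{\cite[Theorem 2]{HM}}]\label{lem:HM}
Let $\nu$ be a probability measure on $(0,\infty)$ that is not a point mass. The image of $\nu^{\boxtimes t}$ under $s\mapsto s^{1/t}$ converges weakly, as $t\to\infty$, to the law that gives mass $1-\alpha$ to $[0,1/S_\nu(-\alpha)]$ for each $\alpha\in(0,1)$.
\end{lem}

\begin{lem}\label{lem:hopf}
Let $P$ be a Markov kernel with stationary law $\pi$, and let $G$ be bounded with $\int G\,d\pi>0$. There is a state $h$ such that $\sum_{t<L}P^tG(h)\ge0$ for all $L\ge1$.
\end{lem}
\begin{proof}
By Hopf's maximal ergodic lemma \cite{Kr}, the integral of $G$ over the set where one of these sums is negative is at most zero. This set is therefore not the whole space.
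\end{proof}

\begin{lem}\label{lem:var}
For a bounded function $f$, $a\in\R$, $v>0$ and $0\le w\le v$,
\[
\Var f_{v-w}(a+\sqrt wZ)\le\frac wv\Var f(a+\sqrt vZ).
\]
\end{lem}
\begin{proof}
Let $c_n$ be the coefficients of $f(a+\sqrt vZ)$ in the orthonormal Hermite basis. The two variances are $\sum_{n\ge1}c_n^2(w/v)^n$ and $\sum_{n\ge1}c_n^2$.
\end{proof}

\section{An entropy bound for arbitrary initial states}\label{sec:entropy}

We consider finite computations with $J$, of the kind used in \cite{Ya}. Their starting vector is allowed to depend on $J$.

\begin{defn}[Schemes]
A scheme is a list of BL functions $f_j:\R^{j+l}\to\R$, $1\le j\le k$, where $l\ge0$. From a seed $y^0\in\R^N$ and auxiliary vectors $z=(z^1,\dots,z^l)$, it produces inputs $x^j$ and outputs $y^j$ by
\begin{equation}\label{scheme}
x^j=f_j(y^0,\dots,y^{j-1},z),\qquad y^j=Jx^j .
\end{equation}
We write $y=(y^1,\dots,y^k)$ and $\Sigma=g^2(\langle x^ix^j\rangle)_{i,j\le k}$.
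\end{defn}

Let $\gamma_\Sigma$ be the centered Gaussian law with covariance $\Sigma$. We use the same symbol for its density when there is one. For a BL function $\psi$ on $\R^k$, put
\[
\Gamma_\psi(\Sigma):=\log\int e^\psi\,d\gamma_\Sigma .
\]
If $J$ were Gaussian and the inputs deterministic, rotation invariance would make the $N$ coordinates $y_i\in\R^k$ independent with law $\gamma_\Sigma$. The mean of $\psi(y_i)$ would then be at most $\Gamma_\psi(\Sigma)$. The next result bounds the violation of this inequality by a term that does not grow with $k$.

\begin{prop}\label{prop:entropy}
Almost surely, the following holds for every scheme, every BL function $\psi$, every $R>0$ and $a\in\{0,1\}$. Take $y^0=m+\sigma z^0$, where $m\in\R^N$ and $z^0,\dots,z^l$ are independent standard Gaussian vectors. Then
\begin{equation}\label{entropy}
\limsup_{N\to\infty}\ \sup_{\|m\|_N\le R}\E\Big[\langle\psi(y)\rangle-\Gamma_\psi(\Sigma)-\frac{\|y^0-ay^k\|_N^2-\sigma^2}{2\sigma^2}\Big]\le0 .
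\end{equation}
\end{prop}

\begin{proof}
Fix the scheme, $\psi$, $a$ and $\epsilon>0$. In the first two steps we perturb (\ref{scheme}) to $y^j=Jx^j+\epsilon\zeta^j$, where the $\zeta^j$ are further independent standard Gaussian vectors.

\emph{Step 1: an integral that does not involve $m$.} Regard $x$ and $\Sigma$ as functions of $(y^0,y,z)$ through the first equation in (\ref{scheme}). Given $z$, the density of $(y^0,y)$ is
\[
\prod_{i=1}^N\gamma_{\sigma^2}(y_i^0-m_i)\,\gamma_{\epsilon^2I}(y_i-(Jx)_i).
\]
Define
\[
W:=\E_z\int e^{-N\Gamma_\psi(\Sigma+\epsilon^2I)}\prod_{i=1}^Ne^{\psi(y_i)}\gamma_{\sigma^2}(y_i^0-ay_i^k)\,\gamma_{\epsilon^2I}(y_i-(Jx)_i)\,dy^0dy .
\]
For every $m$, we can rewrite this as
\[
W=\E\exp N\Big(\langle\psi(y)\rangle-\Gamma_\psi(\Sigma+\epsilon^2I)-\frac{\|y^0-ay^k\|_N^2-\|y^0-m\|_N^2}{2\sigma^2}\Big).
\]
By Jensen's inequality, the expectation in (\ref{entropy}) for the perturbed scheme, with $\Sigma+\epsilon^2I$ in place of $\Sigma$, is at most $N^{-1}\log W$.

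\emph{Step 2: comparison with Gaussian couplings.} In the integral defining $W$, the inputs do not depend on $J$. The rows of $J$ are independent, so taking $\E_J$ replaces $\gamma_{\epsilon^2I}(y_i-(Jx)_i)$ by $p_x(y_i)$, where
\[
p_x(b):=\E_J\,\gamma_{\epsilon^2I}\Big(b-\frac g{\sqrt N}\sum_{n=1}^N\chi_{1n}x_n\Big),\qquad b\in\R^k .
\]
The vectors $x_n\in\R^k$ are uniformly bounded, and $\gamma_{\epsilon^2I}$ has bounded third derivatives. Replace the $\chi_{1n}$ by Gaussian variables one at a time. This gives the first of the following bounds, and the sub-Gaussian tail gives the second:
\[
|p_x(b)-\gamma_{\Sigma+\epsilon^2I}(b)|\le CN^{-1/2},\qquad p_x(b)\le Ce^{-c|b|^2}.
\]
Both are uniform in $x$ and $b$.

The matrix $\Sigma$ ranges over a compact set. Given $\delta>0$, divide this set into finitely many small cells. For large $N$ and $\Sigma$ in the cell containing $\Sigma_0$, we then have
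\[
\Gamma_\psi(\Sigma+\epsilon^2I)\ge\Gamma_\psi(\Sigma_0+\epsilon^2I)-\delta,\qquad
p_x(b)\le\gamma_{\Sigma_0+\epsilon^2I}(b)+\min(\delta,Ce^{-c|b|^2}).
\]
Insert these bounds and drop the restriction to the cell. The integral now factorizes over $i$. Integrating first in $y_i^0$ and then in $y_i$, we see that each factor is at most
\[
e^\delta\Big(1+e^{2\|\psi\|_\infty}\int\min(\delta,Ce^{-c|b|^2})\,db\Big).
\]
This tends to $1$ as $\delta\to0$, so $\E_JW\le e^{o(N)}$. By Markov's inequality and the Borel--Cantelli lemma, $\limsup N^{-1}\log W\le0$ almost surely.

\emph{Step 3: approximation.} When $\|J\|\le K$, the perturbation changes each input and output by at most $C\epsilon\sum_j\|\zeta^j\|_N$ in the norm $\|\cdot\|_N$. Letting $\epsilon\to0$ along a sequence proves (\ref{entropy}) for the fixed data.

For each $B$, the functions on $\R^n$ with supremum and Lipschitz constant at most $B$ form a separable space under locally uniform convergence. Suppose the $f_j$ converge in this sense. By Chebyshev's inequality, the expected fraction of coordinates at which some argument of $f_j$ exceeds $\rho$ in absolute value is $O(\rho^{-2})$. By induction on $j$, the inputs and outputs converge in mean square, uniformly in $N$ and $\|m\|_N\le R$. The same reasoning applies to $\psi$. It therefore suffices to prove (\ref{entropy}) for countably many schemes and functions $\psi$, which we have done.
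\end{proof}

\section{The stationary law}\label{sec:stat}

In this section we prove Theorem \ref{thm:stat}. Fix a realization of the matrices for which Proposition \ref{prop:entropy} holds and $\|J\|\le K$ for large $N$. Fix also arbitrary deterministic initial states $h(0)=h_N(0)$ and a nonprincipal ultrafilter $\mathcal U$ on the integers.

\subsection{The limit space}

For each $N$, take independent standard Gaussian vectors $\xi(1),\xi(2),\dots$ and $z^1,z^2,\dots$. The first family drives the chain. Consider sequences $x=(x_N)$ of $\R^N$-valued functions of these vectors with $\sup_N\E\|x_N\|_N^2<\infty$, and set
\[
(x,y):=\lim_{\mathcal U}\E\langle x_Ny_N\rangle,\qquad\|x\|^2:=(x,x),\qquad[x]:=(x,\mathbf 1).
\]
Modulo null vectors these sequences form a Hilbert space $\cH$, the ultraproduct of the underlying $L^2$ spaces. The matrix $J$ acts on $\cH$ with norm at most $K$. A Lipschitz function on $\R^k$ acts coordinatewise as a Lipschitz map $\cH^k\to\cH$. We write $\wto$ for weak convergence in $\cH$.

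Consider all schemes with seed $h(1)$ and auxiliary vectors chosen among $\xi(2),\xi(3),\dots$ and $z^1,z^2,\dots$. Let $\cX\subset\cH$ be the closure of the set of their inputs. Define $\cX_0\subset\cX$ in the same way without using the $z^j$. Two schemes can be merged into one, so both spaces are linear. They are separable by Step 3 above. If $x^1,\dots,x^l$ lie in one of them, then so does any BL function of $Jx^1,\dots,Jx^l$ and of finitely many of its auxiliary vectors. In particular, $\phi(h(t))\in\cX_0$ for $t\ge1$.

\begin{lem}\label{lem:limit}
(i) For $x^1,\dots,x^k\in\cX$ and a BL function $\psi$ on $\R^k$,
\begin{equation}\label{budget}
[\psi(Jx^1,\dots,Jx^k)]\le\Gamma_\psi\big(g^2(x^i,x^j)_{i,j\le k}\big)+\frac{K^2}{2\sigma^2}.
\end{equation}
(ii) Let $x\in\cX_0$, and run a scheme without auxiliary vectors from the seed $y^0=Jx+\sigma z^1$. For a BL function $\psi$ on $\R$,
\begin{equation}\label{closing}
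[\psi(y^k)]\le\log\E e^{\psi(g\|x^k\|Z)}+\frac{\|y^0-y^k\|^2-\sigma^2}{2\sigma^2}.
\end{equation}
\end{lem}
\begin{proof}
Both sides are norm continuous in the given vectors, so we may assume that these are inputs of a single scheme. Every input that occurs is then a bounded vector and a Lipschitz function of finitely many Gaussian vectors, uniformly in $N$. By the Gaussian Poincar\'e inequality, the entries of $\Sigma$ have variance $O(1/N)$. Hence we may replace $\Sigma$ by its mean in (\ref{entropy}). For (i), take $a=0$ and $m=J\phi(h(0))$. For (ii), condition on the $\xi(t)$, and take $a=1$ and $m=Jx$.
\end{proof}

\subsection{Weakly convergent inputs}

The constant in (\ref{budget}) does not depend on $k$. As a result, $J$ turns whatever is lost in a weak limit into independent Gaussian noise.

\begin{lem}\label{lem:weak}
Let $x_n\in\cX$ satisfy $x_n\wto x$ and $\|x_n-x\|^2\to s$. For every BL function $f$,
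\[
f(Jx_n)\wto f_{g^2s}(Jx).
\]
\end{lem}
\begin{proof}
The case $s=0$ is immediate, so let $s>0$. The vectors $w=u(Jx^1,\dots,Jx^l)$, with $u$ BL and $x^i\in\cX$, form a linear space that contains both sides. It thus suffices to test against such $w$, and we may take $x^1=x$. If the claim fails, then after changing the sign of $u$ if necessary, there is $\delta>0$ with
\[
\big(w,f(Jx_n)-f_{g^2s}(Jx)\big)\ge\delta\qquad\text{for infinitely many }n.
\]
Fix an integer $R$. Since $x_n-x\wto0$, we can apply the Gram--Schmidt procedure to $R$ such vectors $x_n-x$ with rapidly increasing indices, changing each as little as we like. This gives $e_1,\dots,e_R\in\cX$, orthogonal to each other and to all the $x^i$, such that $\|e_j\|^2=s$ and
\[
\big(w,f(Jx+Je_j)-f_{g^2s}(Jx)\big)\ge\delta/2 .
\]
Apply (\ref{budget}) to $x^1,\dots,x^l,e_1,\dots,e_R$ and
\[
\psi(b,c)=\beta\sum_{j=1}^Ru(b)\big(f(b_1+c_j)-f_{g^2s}(b_1)\big),\qquad b\in\R^l,\ c\in\R^R .
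\]
Under the Gaussian law in (\ref{budget}), the $c_j$ are independent with variance $g^2s$ and are independent of $b$. Given $b$, the terms of the sum are thus independent, centered and bounded by $B:=2\|u\|_\infty\|f\|_\infty$. Hoeffding's lemma gives $\Gamma_\psi\le R\beta^2B^2/2$. With $\beta=\delta/(2B^2)$, we obtain $R\delta^2/(8B^2)\le K^2/(2\sigma^2)$. This is false for large $R$.
\end{proof}

\subsection{The mean-field map}

Let
\[
\Omega:=\{(x,r)\in\cX_0\times\R:\ \|x\|^2\le r\le1\},
\]
with the weak topology in the first variable. This space is compact and metrizable. One should think of $x$ as the predictable part of the activity $\phi(h)$, and of $r$ as its total mean square. Define $\Theta:\Omega\to\Omega$ by
\[
\Theta(x,r):=\big(\phi_v(Jx),\,[(\phi^2)_v(Jx)]\big),\qquad v=v(x,r):=\sigma^2+g^2(r-\|x\|^2).
\]
The image lies in $\Omega$ by Jensen's inequality.

\begin{lem}\label{lem:cont}
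For every BL function $f$, the map $(x,r)\mapsto f_{v(x,r)}(Jx)$ is continuous from $\Omega$ to $\cH$ with its weak topology. In particular, $\Theta$ is continuous.
\end{lem}
\begin{proof}
Let $(x_n,r_n)\to(x,r)$. Along a subsequence, $\|x_n-x\|^2$ tends to some $s$. Then $v(x_n,r_n)\to v':=v(x,r)-g^2s$, and $f_{v(x_n,r_n)}\to f_{v'}$ uniformly. By Lemma \ref{lem:weak}, $f_{v'}(Jx_n)\wto f_{v'+g^2s}(Jx)=f_{v(x,r)}(Jx)$.
\end{proof}

\begin{lem}[Recurrent states are Gaussian]\label{lem:rec}
Let $(x_t,r_t)=\Theta^t(x_0,r_0)$, and suppose that $\|x_{p_n}-x_0\|\to0$ for some sequence $p_n\to\infty$. Then, for every BL function $\psi$,
\[
[\psi(Jx_0)]=\E\psi(g\|x_0\|Z).
\]
\end{lem}
\begin{proof}
Write $m_t=Jx_t$ and $v_t=v(x_t,r_t)\in[\sigma^2,\sigma^2+g^2]$. We construct a scheme that starts from a noisy copy of $m_0$ and approaches the orbit. Put $w_0=\sigma^2$ and $y_0^{(j)}=m_0+\sigma z^j$ for $j\ge1$. Define recursively
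\[
x_{t+1}^{(j)}=\phi_{v_t-w_t}(y_t^{(j)}),\qquad y_{t+1}^{(j)}=Jx_{t+1}^{(j)},\qquad w_{t+1}=g^2\|x_{t+1}^{(j)}-x_{t+1}\|^2 .
\]
The number $w_{t+1}$ does not depend on $j$, because exchanging $z^1$ and $z^j$ is an isometry of $\cH$ that fixes $\cX_0$. We prove by induction that $w_t\le v_t$, so that the recursion makes sense, and that
\begin{equation}\label{replica}
f(y_t^{(j)})\wto f_{w_t}(m_t)\quad\text{as }j\to\infty,\qquad\text{for every BL function }f .
\end{equation}

For $t=0$, the vectors $f(y_0^{(j)})-f_{\sigma^2}(m_0)$ are bounded and mutually orthogonal, which gives (\ref{replica}). Assume the claim at time $t$. Taking $f=\phi_{v_t-w_t}$ in (\ref{replica}) gives $x_{t+1}^{(j)}\wto\phi_{v_t}(m_t)=x_{t+1}$. These vectors lie in $\cX$, so Lemma \ref{lem:weak} gives (\ref{replica}) at time $t+1$. Next take $f=(\phi_{v_t-w_t})^2$ and use Lemma \ref{lem:var}:
\begin{align*}
w_{t+1}&=g^2\lim_j\big(\|x_{t+1}^{(j)}\|^2-\|x_{t+1}\|^2\big)
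=g^2\big[((\phi_{v_t-w_t})^2)_{w_t}(m_t)-\phi_{v_t}(m_t)^2\big]\\
&\le\frac{w_t}{v_t}\,g^2\big[(\phi^2)_{v_t}(m_t)-\phi_{v_t}(m_t)^2\big]=\frac{w_t}{v_t}(v_{t+1}-\sigma^2).
\end{align*}
This completes the induction. It also shows that
\[
\frac{w_{t+1}}{v_{t+1}}\le\frac{g^2}{\sigma^2+g^2}\,\frac{w_t}{v_t},
\]
so $w_t\to0$.

Along the sequence $p=p_n$, we therefore have $x_p^{(1)}\to x_0$ and $y_p^{(1)}\to m_0$ in norm. In particular $\|y_0^{(1)}-y_p^{(1)}\|^2\to\sigma^2$. The vectors $x_1^{(1)},\dots,x_p^{(1)}$ are the inputs of a scheme with seed $Jx_0+\sigma z^1$. Passing to the limit in (\ref{closing}) gives
\[
[\psi(m_0)]\le\log\E e^{\psi(g\|x_0\|Z)}.
\]
Replace $\psi$ by $\beta\psi$, divide by $\beta$, and let $\beta\to0$ from both sides.
\end{proof}

\begin{prop}\label{prop:unique}
Let $r_*=\E\phi(\sqrt{q_*}Z)^2$. Every $\Theta$-invariant probability measure on $\Omega$ is the point mass at $(0,r_*)$.
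\end{prop}
\begin{proof}
Since $\cX_0$ is separable, the weak and norm topologies have the same Borel sets. By the Poincar\'e recurrence theorem, almost every point is recurrent in the norm topology. Thus Lemma \ref{lem:rec} applies to almost every $(x,r)$.

Write $(x',r')=\Theta(x,r)$ and $q=\sigma^2+g^2r$, so that $q=v+g^2\|x\|^2$. The lemma gives $r'=\E\phi(\sqrt qZ)^2$, that is, $\sigma^2+g^2r'=F(q)$. The law of $q$ is therefore invariant under $F$. Hence $q=q_*$ and $r=r_*$ almost everywhere. Since $\phi$ is odd, Lemmas \ref{lem:rec} and \ref{lem:var} give
\[
\|x'\|^2=\Var\phi_v(g\|x\|Z)\le\frac{g^2r_*}{q_*}\|x\|^2 .
\]
We have $g^2r_*<q_*$, so invariance forces $x=0$ almost everywhere.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stat}}

For $t\ge1$, let $\omega_t=(\phi(h(t)),\|\phi(h(t))\|^2)\in\Omega$. Then $v(\omega_t)=\sigma^2$. The points $\Theta\omega_t$ and $\omega_{t+1}$ have the same second component. Their first components differ by
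\[
\phi(h(t+1))-\phi_{\sigma^2}(J\phi(h(t))).
\]
These vectors are bounded martingale differences, so they are orthogonal and tend weakly to zero. As $\Theta$ is continuous, every limit point of the measures $L^{-1}\sum_{t\le L}\delta_{\omega_t}$ is invariant. By Proposition \ref{prop:unique}, these measures converge to $\delta_{(0,r_*)}$.

Fix a BL function $f$. The function $(x,r)\mapsto[f_{v(x,r)}(Jx)]$ is continuous by Lemma \ref{lem:cont}. It equals $[f(h(t+1))]$ at $\omega_t$ and $f_{q_*}(0)$ at $(0,r_*)$. Put $\Delta(h):=|\langle f(h)\rangle-f_{q_*}(0)|$. For fixed $t$, the Poincar\'e inequality gives $\Var\langle f(h(t))\rangle=O(1/N)$. We conclude that
\begin{equation}\label{cesaro}
\lim_{L\to\infty}\lim_{\mathcal U}\frac1L\sum_{t<L}\E\Delta(h(t))=0 .
\end{equation}
This holds for every choice of the initial states and of $\mathcal U$.

Suppose that $\int\Delta\,d\pi_N>\epsilon$ for some $\epsilon>0$ and infinitely many $N$. For these $N$, Lemma \ref{lem:hopf} with $G=\Delta-\epsilon$ gives a state $h_N(0)$ from which $L^{-1}\sum_{t<L}\E\Delta(h(t))\ge\epsilon$ for every $L$. Choosing $\mathcal U$ to contain this set of $N$ contradicts (\ref{cesaro}). \qed

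\section{Singular values of finite products}\label{sec:finite}

We now prove Proposition \ref{prop:finite}. Fix $t$ and $p$. For diagonal matrices $\mathbf D=(D_0,\dots,D_{t-1})$ with entries in $[0,1]$, put
\[
M=JD_{t-1}\cdots JD_0,\qquad H(J,\mathbf D)=N^{-1}\Tr(M^TM)^p .
\]
The singular values of $M$ are bounded, so it suffices to find the limit of $H$ for each $p$.

\subsection{Comparison with independent Gaussian factors}

Let $\mathbf D$ be deterministic. Expand $\E_JH$ as a sum over closed walks of length $2tp$, as is done for powers in \cite{AGT}. A walk contributes only if each entry of $J$ that it uses appears at least twice. It then has at most $tp+1$ vertices, and the walks with fewer vertices contribute $O(1/N)$ uniformly in $\mathbf D$. A walk with $tp+1$ vertices goes around a tree. It crosses each edge once through $J$ and once, in the opposite direction, through $J^T$.

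Assign the levels $0,1,\dots,t,\dots,1,0$ to the successive indices in each factor $M^TM$. An index of level $s<t$ carries entries of $D_s$. A step through $J^T$ raises the level by one, and a step through $J$ lowers it by one. Between two visits to a vertex of the tree, the steps cancel in pairs. Each vertex therefore has a single level, and the two crossings of an edge join the same two levels.

It follows that the leading terms do not change if the $t$ factors $J$ in $M$ are replaced by independent Gaussian matrices of the same variance. These terms form a fixed polynomial in the moments $N^{-1}\Tr D_s^j$, up to $O(1/N)$. The independent Gaussian factors are rotation invariant, so asymptotic freeness \cite{MiS} identifies the limit. Whenever the empirical laws of the $D_s$ tend to the law of $d$, we obtain
\begin{equation}\label{mean}
\E_JH(J,\mathbf D)\to\int u^p\,\nu^{\boxtimes t}(du).
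\end{equation}

\subsection{Uniformity in the diagonal factors}

We reduce to convex functions, in the spirit of \cite{MSz}. On the convex set $\{\|J\|\le K\}$, with the Hilbert--Schmidt norm, the gradient of $H$ is bounded by $CN^{-1/2}$ and its Hessian by $CN^{-1}$. On this set, $H$ is thus the difference of the two convex $C'N^{-1/2}$-Lipschitz functions $H+CN^{-1}\|J\|_{HS}^2$ and $CN^{-1}\|J\|_{HS}^2$. Extend each of them to all matrices as the supremum of its supporting affine functions. As functions of $(\chi_{ij})$, the extensions are convex and $O(1/N)$-Lipschitz.

Let $\mathcal E$ be the event that $\|J\|\le K$ and $\max|\chi_{ij}|\le\log N$. The probabilities of its complement are summable in $N$. Apply Lemma \ref{lem:tal} to the two extensions, conditionally on the bound for the entries. This gives numbers $c_{\mathbf D}$ such that, for every $\delta>0$,
\[
\PP\big(\mathcal E,\ |H-c_{\mathbf D}|>\delta\big)\le8\exp(-c\delta^2N^2/\log^2N).
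\]
Since $\E_JH^2\le C$ by Lemma \ref{lem:norm}, we have $c_{\mathbf D}=\E_JH+o(1)$ uniformly in $\mathbf D$.

The set of all $\mathbf D$ has a $\delta$-net in the supremum norm with at most $(1+1/\delta)^{Nt}$ points. Both $\E_JH$ and, on $\mathcal E$, the function $H$ are $O(1)$-Lipschitz in this norm. A union bound and the Borel--Cantelli lemma give
\[
\sup_{\mathbf D}\big|H(J,\mathbf D)-\E_JH(\cdot,\mathbf D)\big|\to0\qquad\text{almost surely.}
\]
Together with (\ref{mean}), this proves Proposition \ref{prop:finite}. \qed

\section{Lower bound for long products}\label{sec:glue}

The upper bound in (\ref{sandwich}) is part of (\ref{kingman}). For the lower bound, we must rule out that one stretch of the orbit contracts the directions expanded by the previous stretch. We use two lemmas.

\begin{lem}\label{lem:minors}
Almost surely, for large $N$, every minor of $J$ has absolute value at least $e^{-CN}$.
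\end{lem}
\begin{proof}
The absolute value of a $k\times k$ minor is the product of the distances from each column to the span of the earlier ones. Condition on the earlier columns, and let $j$ be the codimension of their span. By Lemma \ref{lem:RV}, the distance is at most $u\sqrt{j/N}$ with probability at most $(Cu)^j$. Its moment of order $-1/2$ is therefore at most $C(N/j)^{1/4}$. The moment of order $-1/2$ of the minor is then at most $C^k(N^k/k!)^{1/4}\le e^{C'N}$. There are at most $4^N$ minors, so Markov's inequality and the Borel--Cantelli lemma finish the proof.
\end{proof}

\begin{lem}\label{lem:affine}
Let $P$ be a real polynomial in $n$ variables that is affine in each variable, and let $b\ne0$ be one of its coefficients. If $d_1,\dots,d_n$ are independent copies of $\phi'(\sigma Z)$, then
\[
\E|P(d_1,\dots,d_n)|^{-\kappa}\le C^n|b|^{-\kappa}.
\]
\end{lem}
\begin{proof}
We have $\E|u+wd_1|^{-\kappa}\le C\max(|u|,|w|)^{-\kappa}$. Indeed, this follows from Assumption \ref{ass}(iii) if $|w|\ge|u|/2$, and otherwise $|u+wd_1|\ge|u|/2$. Write $P=P_0+P_1d_n$, integrate over $d_n$, and apply induction to whichever of $P_0,P_1$ contains the coefficient $b$.
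\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:glue}]
Suppose that $\|J\|\le K$ and that the bound of Lemma \ref{lem:minors} holds. We claim that for all $s,t\ge1$,
\begin{equation}\label{super}
A_k(s+t+2)\ge A_k(s)+A_k(t)-CN .
\end{equation}
Iterating (\ref{super}) gives $A_k(n(t+2)-2)\ge nA_k(t)-nCN$. Dividing by $n(t+2)$ and letting $n\to\infty$ then gives the lower bound in (\ref{sandwich}).

To prove the claim, start the chain from $\pi_N$ and write
\[
M(s+t+2)=(M'J)\,D(s+1)JD(s)\,M(s),\qquad M':=JD(s+t+1)\cdots JD(s+2).
\]
By stationarity, $M'$ has the law of $M(t)$. Since $\|\wedge^kJ^{-1}\|\le K^N/|\det J|$, we have
\[
\|\wedge^k(M'J)\|\ge e^{-CN}\|\wedge^kM'\|.
\]
Choose measurably a top right singular vector $u$ of $\wedge^k(M'J)$ and a top left singular vector $w$ of $\wedge^kM(s)$, both of unit length. Then
\[
\|\wedge^kM(s+t+2)\|\ge\|\wedge^k(M'J)\|\,\|\wedge^kM(s)\|\,|P|,
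\]
where
\[
P:=u^T\wedge^k\!\big(D(s+1)JD(s)\big)\,w=\sum_{|I|=|I'|=k}u_I\,w_{I'}\det J_{II'}\prod_{i\in I}\phi'(h_i(s+1))\prod_{i\in I'}\phi'(h_i(s)).
\]
It remains to show that $\E\log|P|\ge-CN$.

The polynomial $P$ is affine in each of the $2N$ diagonal entries of $D(s)$ and $D(s+1)$, and different pairs $(I,I')$ give different monomials. Each of $u,w$ has a coordinate of absolute value at least $2^{-N/2}$. By Lemma \ref{lem:minors}, some coefficient of $P$ has absolute value at least $e^{-CN}$.

Let $\mathbb Q$ be the law of the chain modified so that $h(s)$, $h(s+1)$ and $h(s+2)$ are fresh Gaussian vectors with mean zero and covariance $\sigma^2I$. All other transitions are unchanged. The relative entropy of the true law with respect to $\mathbb Q$ is
\[
\frac N{2\sigma^2}\sum_{n=s-1}^{s+1}\E\|J\phi(h(n))\|_N^2\le\frac{3K^2N}{2\sigma^2}.
\]
The vector $w$ depends only on times before $s$, and $u$ only on times after $s+1$. Under $\mathbb Q$, the $2N$ variables of $P$ are therefore independent copies of $\phi'(\sigma Z)$, independent of its coefficients. Lemma \ref{lem:affine} gives $\E_{\mathbb Q}|P|^{-\kappa}\le e^{CN}$. By the Donsker--Varadhan inequality,
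\[
-\kappa\,\E\log|P|\le\frac{3K^2N}{2\sigma^2}+\log\E_{\mathbb Q}|P|^{-\kappa}\le C'N .
\]
This proves (\ref{super}).
\end{proof}

\end{document}
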